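\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\nn}{\mathbf n}
\newcommand{\mm}{\mathbf m}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Neumann problem and parabolic uniform rectifiability]{The Neumann problem for the heat equation and parabolic uniform rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, if the $L^p$ Neumann problem for the heat equation is well posed in a time-varying open set $\Omega\subset\R^n\times\R$ for one exponent $1<p<\infty$, then $\partial\Omega$ is parabolic uniformly rectifiable. The background assumptions are Ahlfors regularity and a time-synchronized two-sided corkscrew condition. No flatness, connectivity or graph structure is required, and the result also holds for oblique derivative problems with bounded measurable vector fields. It has the following consequences:
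\begin{itemize}
\item Above an arbitrary $\mathrm{Lip}(1,1/2)$ graph, the Lewis-Murray condition $D_t^{1/2}\psi\in\mathrm{BMO}$ is necessary for the well-posedness of the Neumann problem in any $L^p$.
\item If the boundary is also time-symmetric Ahlfors regular, then the well-posedness of the Neumann problem implies that the Dirichlet problem is solvable in some $L^q$.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Solving the heat equation with $L^p$ boundary data in a moving domain requires more regularity in time than scaling suggests. Above the graph of a $\mathrm{Lip}(1,1/2)$ function $\psi$, the classical results for the Dirichlet and Neumann problems \cite{LM95,HL96,HL05} assume that the half-order time derivative $D^{1/2}_t\psi$ belongs to parabolic $\mathrm{BMO}$, or equivalently that the graph is parabolic uniformly rectifiable. S.~Bortz, S.~Hofmann, J.~M.~Martell, and K.~Nystr\"om \cite{BHMN25a} proved that this condition is necessary for the Dirichlet problem. To our knowledge, its necessity for the Neumann problem has remained open. We prove it here, for a class of open sets which contains all $\mathrm{Lip}(1,1/2)$ graph domains.

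Let $n\geq1$. We write $X=(x,t)\in\R^n\times\R$ and $\|X\|:=\max\{|x|,|t|^{1/2}\}$. Balls $B(X,r)$ and distances refer to this norm, $\nabla$ is the spatial gradient, and $W(x,t):=(4\pi t)^{-n/2}e^{-|x|^2/4t}\chi_{\{t>0\}}$ is the heat kernel. For an open set $\Omega$ with nonempty boundary, we set
\[
\Sigma:=\partial\Omega,\qquad \Omega^-:=\R^{n+1}\setminus\overline\Omega,\qquad \delta(X):=\dist(X,\Sigma).
\]

\begin{definition}\label{def:adm}
Let $\sigma$ be a Radon measure supported on $\Sigma$. The pair $(\Omega,\sigma)$ is \emph{$A$-admissible} if, for all $Z\in\Sigma$ and $r>0$,
\begin{enumerate}
\item[(i)] $A^{-1}r^{n+1}\leq\sigma(B(Z,r))\leq Ar^{n+1}$;
\item[(ii)] there are points $X^+,X^-$ with the same time coordinate such that
\[
B(X^+,r/A)\subset\Omega\cap B(Z,r),\qquad B(X^-,r/A)\subset\Omega^-\cap B(Z,r).
\]
\end{enumerate}
\end{definition}

Condition (i) makes $\sigma$ comparable to the parabolic Hausdorff measure on $\Sigma$. Condition (ii) is the weak time-synchronized two cube condition of \cite{BHHLN22}, with one cube on each side of $\Sigma$.

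A \emph{vertical half-space} is a set $H=\{l>0\}$, where $l(x,t)=e\cdot x-c$ and $|e|=1$. Taking the infimum over such functions $l$, we define
\[
\beta(Z,r)^2:=\inf_l\ r^{-n-3}\int_{B(Z,r)}l^2\,d\sigma .
\]
Following \cite{HLN04}, we say that $\Sigma$ is \emph{parabolic uniformly rectifiable} if
\begin{equation}\label{eq:UR}
\int_0^R\int_{B(Z_0,R)}\beta(Z,r)^2\,d\sigma(Z)\,\frac{dr}r\leq CR^{n+1}\qquad\text{for all }Z_0\in\Sigma,\ R>0.
\end{equation}

The nontangential maximal function of a function $F$ on $\Omega$ is
\[
NF(Z):=\sup\{|F(X)|:X\in\Omega,\ \|X-Z\|<2\delta(X)\},\qquad Z\in\Sigma.
\]
By Lemma \ref{lem:normal} below, almost every time slice $\Omega_t$ has locally finite perimeter, and $d\sigma_*:=d\mathcal H^{n-1}|_{\partial^*\Omega_t}\,dt$ satisfies $\sigma_*\lesssim\sigma$. We denote by $\nu$ the outer unit normal of the slices. The \emph{$L^p$ Neumann problem is well posed} if, for every $g\in L^p(\sigma_*)$, there is a caloric function $u$ in $\Omega$, unique up to locally constant functions, such that $N(\nabla u)\in L^p(\sigma)$ and $\nu\cdot\nabla u\to g$ nontangentially $\sigma_*$-a.e., and if this function satisfies
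\[
\|N(\nabla u)\|_{L^p(\sigma)}\leq C_N\|g\|_{L^p(\sigma_*)}.
\]

\begin{theorem}\label{thm:neumann}
Let $(\Omega,\sigma)$ be $A$-admissible. If the $L^p$ Neumann problem for the heat equation is well posed in $\Omega$ for some $1<p<\infty$, then $\Sigma$ is parabolic uniformly rectifiable, with a constant depending only on $n$, $A$, $p$, and $C_N$.
\end{theorem}

We only need an a priori estimate for the potentials in the class
\[
\mathcal P:=\{W*h:\ h\in C_c^\infty(\Omega^-)\},
\]
and we can allow the full gradient on its right-hand side.

\begin{theorem}\label{thm:main}
Let $(\Omega,\sigma)$ be $A$-admissible and let $1<p<\infty$. Suppose that
\begin{equation}\label{eq:G}
\|N(\nabla u)\|_{L^p(\sigma)}\leq C_G\|\nabla u\|_{L^p(\sigma)}\qquad\text{for all }u\in\mathcal P.
\end{equation}
Then \eqref{eq:UR} holds, with $C$ depending only on $n$, $A$, $p$, and $C_G$.
\end{theorem}

Theorem \ref{thm:neumann} follows from Theorem \ref{thm:main}. Indeed, every $u\in\mathcal P$ is smooth in $\R^{n+1}$ and caloric in $\Omega$, and $N(\nabla u)(Z)\leq C_u(1+\|Z\|)^{-n-1}$, which belongs to $L^p(\sigma)$. By uniqueness, $u$ is the solution with datum $\nu\cdot\nabla u$, and this gives \eqref{eq:G}. The same argument applies to any formulation of the problem which accepts these potentials as solutions. It also applies when $\nu$ is replaced by an arbitrary bounded measurable vector field.

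A $\mathrm{Lip}(1,1/2)$ graph is parabolic uniformly rectifiable if and only if its defining function has a half-order time derivative in parabolic $\mathrm{BMO}$, see \cite[Section 2]{HLN04} and \cite[Section 2]{BHMN25a}. Hence, we obtain the following converse to the Hofmann-Lewis theory, with no restriction on the size of the Lipschitz constant.

\begin{corollary}
Let $\Omega=\{x_1>\psi(x',t)\}$, where $\psi$ is $\mathrm{Lip}(1,1/2)$ on $\R^{n-1}\times\R$. If the $L^p$ Neumann problem is well posed in $\Omega$ for some $1<p<\infty$, then $D_t^{1/2}\psi$ belongs to parabolic $\mathrm{BMO}$.
\end{corollary}

The conclusion of Theorem \ref{thm:main} is optimal. We say that $\Sigma$ is \emph{time-symmetric Ahlfors regular} if the lower bound in Definition \ref{def:adm}(i) holds separately for the past and future halves of $B(Z,r)$.

\begin{corollary}\label{cor:equiv}
Let $(\Omega,\sigma)$ be admissible, with $\Sigma$ time-symmetric Ahlfors regular. The following are equivalent:
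\begin{enumerate}
\item[(a)] The estimate \eqref{eq:G} holds for some $1<p<\infty$.
\item[(b)] $\Sigma$ is parabolic uniformly rectifiable.
\item[(c)] The $L^q$ Dirichlet problem for the heat equation is solvable in $\Omega$ for some $1<q<\infty$.
\end{enumerate}
All three hold if the $L^p$ Neumann problem is well posed for some $1<p<\infty$.
\end{corollary}

Here, (a)$\Rightarrow$(b) is Theorem \ref{thm:main}. The implication (b)$\Rightarrow$(c), for time-symmetric Ahlfors regular boundaries with corkscrews on both sides, is \cite[Corollary 1]{BHHLN22}. For (c)$\Rightarrow$(a), note that the components of $\nabla u$, for $u\in\mathcal P$, are caloric, continuous on $\overline\Omega$, and vanish at infinity, so they solve the Dirichlet problem with their own boundary values as data. We do not claim that (b) is sufficient for the Neumann problem.

\subsection{History and motivation}
In Lipschitz cylinders, the Neumann problem for the heat equation was solved by R.~Brown \cite{Br90}. In moving domains, R.~Kaufman and J.-M.~Wu \cite{KW88} found $\mathrm{Lip}(1,1/2)$ graphs with singular caloric measure. J.~Lewis and M.~Murray \cite{LM95} showed that the Dirichlet problem is solvable in some $L^q$ if $D^{1/2}_t\psi\in\mathrm{BMO}$. S.~Hofmann and J.~Lewis \cite{HL96,HL05} solved the Neumann problem when this $\mathrm{BMO}$ norm is small.

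The necessity theorem of \cite{BHMN25a} was extended beyond graphs in \cite{BHMN25b}, and \cite{BHHW26} derives uniform rectifiability from Carleson measure estimates for bounded solutions. These works rely on positive objects, namely caloric measure and the Green function, whereas \eqref{eq:G} only provides vector-valued representing densities. Our argument also gives a different proof of the theorem in \cite{BHMN25a}, through (c)$\Rightarrow$(a)$\Rightarrow$(b). It does not recover \cite{BHMN25b}, where no exterior corkscrews are assumed. For uniform rectifiability as a consequence of $L^2$ bounds for the parabolic Riesz transform, see \cite{Hof26,HHM26}.

For the Laplacian, A.~Merlo, M.~Mourgoglou, and C.~Puliatti \cite{MMP26} proved that Neumann solvability implies uniform rectifiability in bounded corkscrew domains with Ahlfors regular boundary. They test the Cauchy-Clifford operator with solutions whose datum equals $1$ on a ball. Such solutions cannot detect regularity in time: the function $u=-x_1$ has datum $1$ in every domain $\{x_1>\psi(t)\}$. Accordingly, our proof uses the uniqueness of solutions, and not their existence.

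\subsection{Main ideas of the proof and outline of the paper}
The central object is the Hessian of the adjoint single layer potential in the exterior,
\begin{equation}\label{eq:M}
M(Y):=\int\nabla^2W(Z-Y)\,d\sigma(Z),\qquad Y\in\Omega^-.
\end{equation}
After the preliminaries of Section \ref{sec:prelim}, we prove a Carleson estimate for $M$ in Section \ref{sec:tb}, by a local $Tb$ argument. Integration by parts controls the tangential components of $M$. The normal component requires a testing field whose averages are transversal to the boundary. We obtain it by applying duality in \eqref{eq:G} to a long row of poles parallel to $\Sigma$. The stopping time and the splitting into finitely many directions follow the scheme of \cite{AHLMT02}. Testing functions combining normal and tangential information appear in \cite{GH17,MMP26}.

The second step shows that this one-sided estimate implies \eqref{eq:UR}. It is a parabolic counterpart of the square function criterion of G.~David and S.~Semmes \cite{DS93}. Outside a Carleson family of cubes, $\Omega$ is close to a moving half-space $\{x\cdot e>\psi(t)\}$. The rigidity statements that we need are therefore one-dimensional, and we prove them in Section \ref{sec:rigidity}. In Section \ref{sec:key}, we turn them into a linear bound for the flatness of $\Omega$, by a blow-up with normalized height in the manner of De Giorgi; a related blow-up for square functions is used in \cite{JNT18}. Section \ref{sec:proof} sums this bound and completes the proof.

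\section{Preliminaries and notation}\label{sec:prelim}

Implicit constants depend on $n$ and $A$ and, where \eqref{eq:G} is used, on $p$ and $C_G$. We write $x=(x_1,x')$, omitting $x'$ if $n=1$, and we denote Lebesgue measure by $|\cdot|$. Note that $|\Sigma|=0$. We often use the bounds $|\nabla^k\partial_t^jW(X)|\lesssim\|X\|^{-n-k-2j}$. All our hypotheses are invariant under translations, spatial rotations, and parabolic dilations.

\subsection{Dyadic cubes}
By \cite{Ch90}, there are nested partitions $\D_k$, $k\in\mathbb Z$, of $\Sigma$ into \emph{cubes} with the following properties. Each $Q\in\D_k$ has side length $\ell(Q):=2^{-k}\geq\diam Q$ and a center $Z_Q$ such that $\Sigma\cap B(Z_Q,c\ell(Q))\subset Q$. Moreover, for some $\theta>0$,
\begin{equation}\label{eq:thin}
\sigma(\{Z\in Q:\dist(Z,\Sigma\setminus Q)\leq\rho\,\ell(Q)\})\lesssim\rho^\theta\sigma(Q),\qquad\rho>0.
\end{equation}
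For two cubes, $P\subset Q$ means that $P$ is $Q$ or one of its descendants. We write $\langle f\rangle_Q$ for the $\sigma$-average of $f$ on $Q$, and
\[
B_Q:=B(Z_Q,10\ell(Q)),\qquad D_Q(X):=\ell(Q)+\|X-Z_Q\|.
\]
Numbers $\alpha(Q)\geq0$ form a \emph{Carleson sequence} if $\sum_{Q\subset Q_0}\alpha(Q)\sigma(Q)\leq C\sigma(Q_0)$ for every cube $Q_0$. We recall the John-Nirenberg type lemma of \cite{DS93}.

\begin{lemma}\label{lem:JN}
Suppose that, for every cube $Q_0$ with $\alpha(Q_0)>0$, we have $\sum_{Q:\,Z\in Q\subset Q_0}\alpha(Q)\leq\Lambda$ for all $Z$ in a subset of $Q_0$ of measure at least $\eta\,\sigma(Q_0)$. Then $\alpha$ is a Carleson sequence with constant $\Lambda/\eta$.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is finitely supported, so that its best Carleson constant $\mathcal C$ is finite. Passing to maximal cubes, it suffices to consider $Q_0$ with $\alpha(Q_0)>0$. The maximal cubes $P\subset Q_0$ with $\sum_{P\subset Q\subset Q_0}\alpha(Q)>\Lambda$ have total measure at most $(1-\eta)\sigma(Q_0)$. The cubes contained in no such $P$ contribute at most $\Lambda\sigma(Q_0)$. Thus $\mathcal C\leq\Lambda+(1-\eta)\mathcal C$.
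\end{proof}

\subsection{Oscillation coefficients}
Let $\mathcal F_Q$ be the class of functions $\phi$ on $\Sigma$ such that
\[
|\phi(Z)|\leq\frac{\ell(Q)}{D_Q(Z)^{n+2}},\qquad
|\phi(Z)-\phi(Z')|\leq\frac{\ell(Q)\|Z-Z'\|}{D_Q(Z)^{n+3}}\quad\text{if }\|Z-Z'\|\leq\tfrac12D_Q(Z).
\]
For a scalar or vector-valued function $f$, we define
\[
\osc(f,Q):=\sup_{\phi\in\mathcal F_Q}\Bigl|\int\phi\,(f-\langle f\rangle_Q)\,d\sigma\Bigr|.
\]
The next estimate is standard Littlewood-Paley theory, and we include the proof.

\begin{lemma}\label{lem:osc}
Let $1<q\leq\infty$, let $Q_0$ be a cube, and let $\|f\|_{L^q(\sigma)}\leq\sigma(Q_0)^{1/q}$. Then, for $\Lambda>0$,
\[
\sigma\Bigl(\Bigl\{Z\in Q_0:\sum_{Q:\,Z\in Q\subset Q_0}\osc(f,Q)^2>\Lambda^2\Bigr\}\Bigr)\lesssim\Lambda^{-1}\sigma(Q_0).
\]
In particular, $\osc(f,Q)^2$ is a Carleson sequence if $f$ is bounded.
\end{lemma}

\begin{proof}
Set $T_kf:=\sum_{Q\in\D_k}\osc(f,Q)\chi_Q$ and $Sf:=(\sum_k(T_kf)^2)^{1/2}$. Let $\mathcal M$ be the Hardy-Littlewood maximal operator of $\sigma$. For $f\in L^2(\sigma)$, let $\Delta_jf$ be the difference of the conditional expectations of $f$ on $\D_{j+1}$ and on $\D_j$.

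If $j\geq k$, the cancellation of $\Delta_jf$ gives $T_k\Delta_jf\lesssim2^{k-j}\mathcal M\Delta_jf$. If $j<k$ and $Z\in R\in\D_{j+1}$, then, since $\Delta_jf$ is constant on $R$,
\[
T_k\Delta_jf(Z)\lesssim\frac{2^{-k}}{2^{-k}+\dist(Z,\Sigma\setminus R)}\,\mathcal M\Delta_jf(Z).
\]
Here $\mathcal M\Delta_jf$ is comparable to a constant on $R$. By \eqref{eq:thin}, in both cases $\|T_k\Delta_jf\|_2\lesssim2^{-c|j-k|}\|\Delta_jf\|_2$. Hence $S$ is bounded on $L^2(\sigma)$.

Suppose that $b$ is supported in a cube $P$ and has mean zero, and let $Z\in\Sigma\setminus B_P$. For $Q\ni Z$, we have $\langle b\rangle_Q=0$ and $\osc(b,Q)\leq\ell(Q)\ell(P)D_Q(Z_P)^{-n-3}\|b\|_1$. Summing over $Q$, we get $Sb(Z)\lesssim\ell(P)\|Z-Z_P\|^{-n-2}\|b\|_1$. The Calder\'on-Zygmund decomposition now shows that $S$ is of weak type $(1,1)$.

For $f$ as in the statement, we apply this to $f\chi_{B_{Q_0}}$. For the remaining part, H\"older's inequality gives $\osc(f\chi_{\Sigma\setminus B_{Q_0}},Q)\lesssim\ell(Q)/\ell(Q_0)$ if $Q\subset Q_0$. The last assertion follows from Lemma \ref{lem:JN}.
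\end{proof}

\subsection{The normal density and moving half-spaces}

\begin{lemma}\label{lem:normal}
There is a vector field $\nn$ on $\Sigma$ with $|\nn|\lesssim1$ such that $\nabla\chi_\Omega=\nn\,\sigma$ in the sense of distributions.
\end{lemma}

\begin{proof}
Let $\chi_\ve$ be the mollification of $\chi_\Omega$ by a standard bump function supported in $B(0,\ve)$. Then $\nabla\chi_\ve(X)=0$ if $\delta(X)\geq\ve$. Otherwise, $|\nabla\chi_\ve(X)|\lesssim\ve^{-1}\lesssim\ve^{-n-2}\sigma(B(X,2\ve))$. Letting $\ve\to0$, we get $|\int_\Omega\operatorname{div}\varphi\,dX|\lesssim\int|\varphi|\,d\sigma$ for all $\varphi\in C_c^\infty(\R^{n+1};\R^n)$.
\end{proof}

\begin{lemma}\label{lem:model}
There is $C_1=C_1(n,A)\geq1$ with the following property. Let $(\Omega_i,\sigma_i)$ be $A$-admissible, with normal densities $\nn_i$, and let $Q_i$ be cubes such that $\ell(Q_i)=1$, $Z_{Q_i}=0$, and $\osc(\nn_i,Q_i)\to0$. Then, along a subsequence, $\langle\nn_i\rangle_{Q_i}\to\kappa e$, where $|e|=1$ and $\kappa\geq C_1^{-1}$, and there is a set
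\[
\Omega=\{x\cdot e>\psi(t)\},\qquad\psi(0)=0,\qquad|\psi(t)-\psi(s)|\leq C_1|t-s|^{1/2},
\]
such that $\sigma_i\to\kappa^{-1}\partial_e\chi_\Omega$ weakly. Moreover, every compact subset of $\Omega$ is contained in $\Omega_i$, and every compact subset of $\Omega^-$ is contained in $\Omega_i^-$, for all large $i$.
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that $\langle\nn_i\rangle_{Q_i}\to a$, that $\sigma_i\to\sigma$ weakly, and that $\partial\Omega_i$ converges locally in the Hausdorff distance to $\Sigma=\operatorname{supp}\sigma$. A closed ball disjoint from $\Sigma$ lies in $\Omega_i$ or in $\Omega_i^-$ for each large $i$. By a diagonal argument, the complement of $\Sigma$ splits into two open sets $\Omega$ and $\Omega^-$ with the last property in the statement. The conditions of Definition \ref{def:adm} pass to the limit, so both sets have boundary $\Sigma$ and $(\Omega,\sigma)$ is $A$-admissible. Since $\osc(\nn_i,Q_i)\to0$, we have $\nabla\chi_\Omega=a\sigma$.

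The mollification of $\chi_\Omega$ at scale $1/A$ has spatial gradient $O(|a|)$. By Definition \ref{def:adm}(ii), it takes the values $0$ and $1$ at two points of $B(0,1)$ with the same time coordinate. Hence $\kappa:=|a|\gtrsim1$. We may assume that $a=\kappa e_1$.

If $v$ is a spatial vector with $v_1\geq0$, then $\chi_\Omega(\cdot+v)\geq\chi_\Omega$ a.e. The open set $\Omega+v$ therefore misses $\Omega^-$, and hence also its closure. Thus $\Omega+v\subset\Omega$ and, similarly, $\Omega^--v\subset\Omega^-$.

Let $(z,t),(y,s)\in\Sigma$, with $z_1<y_1$, and let $\rho>|t-s|^{1/2}$. There are points of $\Omega$ arbitrarily close to $(z,t)$, and points of $\Omega^-$ arbitrarily close to $(y,s)$. By the inclusions above, for every $\xi\in(z_1,y_1)$ the segment $\{(\xi,0,\tau):|\tau-t|<2\rho^2\}$ meets both $\Omega$ and $\Omega^-$, so it meets $\Sigma$. Hence the set
\[
E:=\{(x,\tau):|x'|<\rho,\ |\tau-t|<3\rho^2\}
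\]
contains at least $(y_1-z_1)/(2\rho)-1$ disjoint balls of radius $\rho$ centered on $\Sigma$. On the other hand, $\kappa\sigma=\partial_1\chi_\Omega$ gives $\sigma(E)\lesssim\rho^{n+1}$. Thus $y_1-z_1\lesssim\rho$.

It follows that $\Sigma$ is contained in a graph $\{x_1=\psi(t)\}$, with $\psi$ as in the statement. Each side of this graph lies in $\Omega$ or in $\Omega^-$. Since both sets are nonempty and $\partial_1\chi_\Omega\geq0$, we conclude that $\Omega=\{x_1>\psi(t)\}$.
\end{proof}

\section{The testing fields and the square function estimate}\label{sec:tb}

For $K\geq1$ and a cube $Q$, with $M$ as in \eqref{eq:M}, we define
\[
\mathcal W_K(Q):=\{Y\in\Omega^-\cap B(Z_Q,K\ell(Q)):\delta(Y)\geq\ell(Q)/K\},\qquad
\gamma_K(Q):=\ell(Q)\sup_{\mathcal W_K(Q)}|M|,
\]
where $\sup\varnothing=0$. If $Y\in\mathcal W_K(Q)$, then $Z\mapsto\ell(Q)\,\partial_i\partial_jW(Z-Y)$ belongs to $C_K\mathcal F_Q$. Hence $\gamma_K(Q)\lesssim_K1$, and
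\begin{equation}\label{eq:CM}
\ell(Q)\,\Bigl|\int\partial_i\partial_jW(Z-Y)f(Z)\,d\sigma(Z)-M_{ij}(Y)\langle f\rangle_Q\Bigr|\lesssim_K\osc(f,Q).
\end{equation}
Moreover, Lemma \ref{lem:normal} and a cutoff at infinity give
\begin{equation}\label{eq:parts}
\int\partial_i\partial_jW(Z-Y)\,\nn_k(Z)\,d\sigma(Z)=-\int_\Omega\partial_i\partial_j\partial_kW(X-Y)\,dX,\qquad Y\in\Omega^-.
\end{equation}
These two facts hold for every admissible pair. In the rest of this section we also assume \eqref{eq:G}, and we write $q:=p/(p-1)$.

\begin{proposition}\label{prop:tb}
For every $K\geq1$, the numbers $\gamma_K(Q)^2$ form a Carleson sequence, with a constant depending only on $n$, $A$, $p$, $C_G$, and $K$.
\end{proposition}

\subsection{Construction of the testing fields}

\begin{lemma}\label{lem:test}
There are $\ve_0,c_0>0$ such that, for every cube $Q$ with $\osc(\nn,Q)\leq\ve_0$, there exist $\mm\in L^q(\sigma;\R^n)$ and a cube $Q'\subset Q$ satisfying
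\begin{equation}\label{eq:test1}
\ell(Q')\geq c_0\ell(Q),\qquad\|\mm\|_{L^q(\sigma)}\lesssim\sigma(Q)^{1/q},\qquad|\langle\mm\rangle_{Q'}\cdot\langle\nn\rangle_Q|\geq c_0,
\end{equation}
and
\begin{equation}\label{eq:test2}
\Bigl|\int\nabla^2W(Z-Y)\,\mm(Z)\,d\sigma(Z)\Bigr|\lesssim\frac1{\ell(Q)}\qquad\text{for all }Y\in\Omega^-.
\end{equation}
\end{lemma}

\begin{proof}
We choose three parameters in the following order: a large number $L$, a large power of two $R\geq10(L+C_1)$, and $\ve_0$. We normalize so that $\ell(Q)=R$, $Z_Q=0$, and $\langle\nn\rangle_Q$ is a non-negative multiple of $e_1$. By Lemma \ref{lem:model} and an argument by contradiction, if $\ve_0$ is small enough depending on $R$, then $|\langle\nn\rangle_Q|\geq(2C_1)^{-1}$ and
\begin{equation}\label{eq:slabs}
\begin{aligned}
\{X\in B(0,R):|t|\leq1,\ x_1\geq2C_1\}&\subset\Omega,\\
\{X\in B(0,R):|t|\leq1,\ x_1\leq-2C_1\}&\subset\Omega^-.
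\end{aligned}
\end{equation}
In Steps 1 and 2, the implicit constants are independent of $L$ and $R$.

\smallskip
\emph{Step 1: a potential with almost normal gradient.}
Let $k:=n+3$. Fix a nonzero function $0\leq\zeta\in C_c^\infty((-4C_1,-3C_1)\times(-1,0))$, and a smooth function $\varphi$ on $\R^{n-1}$ with $\varphi=1$ for $|x'|\leq1$ and $\varphi=0$ for $|x'|\geq2$. We define
\[
z:=W*h,\qquad h(X):=\partial_1^k\zeta(x_1,t)\,\varphi(x'/L).
\]
By \eqref{eq:slabs}, $z\in\mathcal P$. We have
\[
z(X)=\int_{-1<s<\min\{t,0\}}\bigl[e^{(t-s)\partial_1^2}\partial_1^k\zeta(\cdot,s)\bigr](x_1)\,\bigl[e^{(t-s)\Delta_{x'}}\varphi(\cdot/L)\bigr](x')\,ds.
\]
Set $\rho:=1+|x_1|+|t|^{1/2}$. The first factor and its $x_1$-derivative are $O(\rho^{-k})$. Since $t-s\leq\rho^2$, the second factor and $L$ times its gradient are $O((1+|x'|/(L\rho))^{-k})$. Hence
\[
|\partial_1z|+L|\nabla_{x'}z|\lesssim\varpi:=(\rho+|x'|/L)^{-k}.
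\]
The weight $\varpi\leq1$ is comparable to a constant on each unit ball, so $\int\varpi^p\,d\sigma\lesssim\int\varpi\,dX\lesssim L^{n-1}$. Therefore,
\begin{equation}\label{eq:tangential}
\|\nabla_{x'}z\|_{L^p(\sigma)}\lesssim L^{-1}L^{(n-1)/p}.
\end{equation}

Let $z_0(x_1,t)$ be the heat potential of $\partial_1^k\zeta$ in one space variable. The function $\partial_1z_0(\cdot,0)$ is the derivative of order $k+1$ of a positive real-analytic Schwartz function. Thus we can fix $\xi\in[3C_1,4C_1]$ with $\partial_1z_0(\xi,0)\neq0$. Consider the poles
\[
X_j:=(\xi,j,0),\qquad j\in\mathbb Z^{n-1},\quad|j|\leq L/2.
\]
As $L\to\infty$, we have $\partial_1z(X_j)\to\partial_1z_0(\xi,0)$ uniformly in $j$. So, for large $L$,
\begin{equation}\label{eq:lower}
\Bigl|\sum_j\partial_1z(X_j)\Bigr|\gtrsim L^{n-1}.
\end{equation}

\emph{Step 2: duality.}
By \eqref{eq:slabs}, $X_j\in\Omega$ and $1\leq\delta(X_j)\leq6C_1$. The sets $\Sigma\cap B(X_j,2\delta(X_j))$ have measure $\gtrsim1$ and bounded overlap, and $N(\nabla u)\geq|\nabla u(X_j)|$ on the $j$-th of them. By H\"older's inequality and \eqref{eq:G},
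\[
\Bigl|\sum_j\partial_1u(X_j)\Bigr|\lesssim L^{(n-1)/q}\|\nabla u\|_{L^p(\sigma)},\qquad u\in\mathcal P.
\]
The Hahn-Banach theorem provides $\mm$ such that
\begin{equation}\label{eq:rep}
\|\mm\|_{L^q(\sigma)}\lesssim L^{(n-1)/q}\qquad\text{and}\qquad\int\mm\cdot\nabla u\,d\sigma=\sum_j\partial_1u(X_j)\quad\text{for all }u\in\mathcal P.
\end{equation}
Taking $u=z$ and using \eqref{eq:tangential} and \eqref{eq:lower}, we obtain
\[
\Bigl|\int\mm_1\,\partial_1z\,d\sigma\Bigr|\geq(c-CL^{-1})L^{n-1}.
\]

\emph{Step 3: choice of the parameters.}
We fix $L$ so that $CL^{-1}\leq c/2$. From now on, $z$ is a fixed smooth function which does not depend on $\Omega$. For $R_0$ large and a dyadic number $\eta\leq1$, consider the step function $\sum_P\partial_1z(Z_P)\chi_P$, where $P$ runs over the cubes of side length $\eta$ that meet $B(0,R_0)$. Choosing first $R_0$ and then $\eta$, we can make it as close to $\partial_1z$ in $L^p(\sigma)$ as we wish, uniformly over admissible pairs. Hence $|\sum_P\partial_1z(Z_P)\int_P\mm_1\,d\sigma|\gtrsim1$, and one of these cubes, which we call $Q'$, satisfies $|\langle\mm_1\rangle_{Q'}|\gtrsim1$. We now fix $R$ so large that $\Sigma\cap B(0,R_0+1)\subset Q$. This proves \eqref{eq:test1}.

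Finally, \eqref{eq:rep} and Fubini's theorem give
\[
\int\nabla W(Z-Y)\cdot\mm(Z)\,d\sigma(Z)=\sum_j\partial_1W(X_j-Y),\qquad Y\in\Omega^-.
\]
Since $\|X_j-Y\|\geq1$, differentiating in the space variable proves \eqref{eq:test2}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tb}}
By Lemma \ref{lem:osc}, the cubes with $\osc(\nn,Q)>\ve_0$ satisfy a Carleson packing condition. Since $\gamma_K\lesssim_K1$, we may discard them. Let $\Lambda$ be a large constant, chosen below. We split the remaining cubes into finitely many families $\mathcal G$, in each of which the vectors $\langle\nn\rangle_Q$ differ by at most $c_0/(4\Lambda)$. It suffices to check the hypothesis of Lemma \ref{lem:JN} for $\alpha:=\gamma_K^2\chi_{\mathcal G}$.

Let $Q_0\in\mathcal G$ and $a:=\langle\nn\rangle_{Q_0}$, and let $\mm$ and $Q'$ be given by Lemma \ref{lem:test} for $Q_0$. Remove from $Q'$ the maximal cubes $P\subset Q'$ with $|\langle\mm\rangle_P\cdot a|<c_0/2$, and call the remaining set $F$. Then
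\[
c_0\sigma(Q')\leq\Bigl|\int_{Q'}\mm\cdot a\,d\sigma\Bigr|\leq C\sigma(Q_0)^{1/q}\sigma(F)^{1/p}+\frac{c_0}2\sigma(Q'),
\]
so $\sigma(F)\gtrsim\sigma(Q_0)$, independently of $\Lambda$. By Lemma \ref{lem:osc} and the weak type of the dyadic maximal operator, we can fix $\Lambda$ so that, for $Z$ in a set $F'\subset F$ with $\sigma(F')\geq\sigma(F)/2$,
\begin{equation}\label{eq:good}
\sup_{Q:\,Z\in Q\subset Q_0}|\langle\mm\rangle_Q|\leq\Lambda,\qquad
\sum_{Q:\,Z\in Q\subset Q_0}\bigl(\osc(\mm,Q)^2+\osc(\nn,Q)^2\bigr)\leq\Lambda^2.
\end{equation}

Let $Q\in\mathcal G$ be such that $Q\subset Q'$ and $Q\cap F'\neq\varnothing$. Put $\bar m:=\langle\mm\rangle_Q$ and $\bar n:=\langle\nn\rangle_Q$. Then $|\bar m|\leq\Lambda$ and
\[
|\bar m\cdot\bar n|\geq|\bar m\cdot a|-\Lambda|\bar n-a|\geq c_0/4.
\]
Let $Y\in\mathcal W_K(Q)$, and let $\mu$ be a row of the matrix $\ell(Q)M(Y)$. By \eqref{eq:CM} and \eqref{eq:test2},
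\[
|\mu\cdot\bar m|\lesssim_K\osc(\mm,Q)+\ell(Q)/\ell(Q_0).
\]
The right-hand side of \eqref{eq:parts} is symmetric in $j$ and $k$, so \eqref{eq:CM} also gives
\[
|\mu_j\bar n_k-\mu_k\bar n_j|\lesssim_K\osc(\nn,Q).
\]
We insert these bounds in the identity
\[
(\bar m\cdot\bar n)\mu_j=(\mu\cdot\bar m)\bar n_j+\sum_k(\mu_j\bar n_k-\mu_k\bar n_j)\bar m_k,
\]
and obtain
\[
\gamma_K(Q)\lesssim_K\osc(\mm,Q)+\osc(\nn,Q)+\ell(Q)/\ell(Q_0).
\]
There are boundedly many cubes between $Q'$ and $Q_0$. Thus \eqref{eq:good} shows that $\sum_{Q:\,Z\in Q\subset Q_0}\alpha(Q)\lesssim_K1$ for $Z\in F'$, as required. \qed

\section{Rigidity in one space variable}\label{sec:rigidity}

Let $w$ be the heat kernel in one space variable. We denote its spatial derivatives by $w'$, $w''$, and $w'''$. The first lemma is a one-dimensional form of the rigidity of domains with constant Poisson kernel, cf.\ \cite{En17}. We prove it by blowing up along an extremizing sequence, a device that goes back to \cite{AC81}.

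\begin{lemma}\label{lem:rigid}
Let $\psi\colon\R\to\R$ be H\"older continuous of order $1/2$, and suppose that
\[
\int_\R w''(\psi(t)-y,t-s)\,dt=0\qquad\text{whenever }y<\psi(s).
\]
Then $\psi$ is constant.
\end{lemma}

\begin{proof}
Let $U^\pm:=\{(y,s):\pm(y-\psi(s))>0\}$ and $\chi:=\chi_{U^+}$. Fix $(y_0,s_0)\in U^-$, and define
\[
F(y,s):=\int_\R\bigl[w'(\psi(t)-y,t-s)-w'(\psi(t)-y_0,t-s_0)\bigr]\,dt .
\]
This function is locally integrable, smooth off the graph of $\psi$, and
\begin{equation}\label{eq:F}
(\partial_s+\partial_y^2)F=\partial_y^2\chi
\end{equation}
in the sense of distributions. By hypothesis, $\partial_yF=0$ in $U^-$, and then $\partial_sF=0$ there by \eqref{eq:F}. So $F=0$ in $U^-$, and $F$ does not depend on the choice of $(y_0,s_0)$. If $y=\psi(s)+\rho$ with $\rho>0$, we may take $(y_0,s_0)=(\psi(s)-\rho,s)$. The integrand is then $O(\rho(\rho+|t-s|^{1/2})^{-3})$, so $F$ is bounded.

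We claim that, if $F=m\chi$ on $\{s>s_1\}$, for a constant $m$ and some $s_1\geq-\infty$, then $m=1$ and $\psi$ is constant on $(s_1,\infty)$. Indeed, \eqref{eq:F} becomes $m\,\partial_s\chi=(1-m)\partial_y^2\chi$. Testing with functions that depend only on $s$ near the graph, we see that $m\psi$ is constant. Hence $m\,\partial_s\chi=0$. Since $\partial_y^2\chi\neq0$, we get $m=1$, and the claim follows.

Let $m:=\sup_{U^+}F$, and take $(y_i,s_i)\in U^+$ with $F(y_i,s_i)\to m$. Put $\rho_i:=y_i-\psi(s_i)$ and
\[
\psi_i(t):=\frac{\psi(s_i+\rho_i^2t)-\psi(s_i)}{\rho_i},\qquad F_i(y,s):=F(\psi(s_i)+\rho_iy,\,s_i+\rho_i^2s).
\]
Then $F_i$ is the function associated with $\psi_i$, with base point $(-1,0)$. Along a subsequence, $\psi_i\to\tilde\psi$ locally uniformly. By dominated convergence, $F_i$ converges off the graph of $\tilde\psi$ to the function $\tilde F$ associated with $\tilde\psi$. Thus $\tilde F=0$ in $\tilde U^-$, $\tilde F\leq m$ in $\tilde U^+$, and $\tilde F(1,0)=m$. The strong maximum principle for the adjoint heat equation gives $\tilde F=m$ in $\tilde U^+\cap\{s>0\}$. By the claim, applied to $\tilde F$, we have $m=1$.

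The same argument shows that $\inf_{U^+}F=1$. Hence $F=\chi$, and the claim implies that $\psi$ is constant.
\end{proof}

We also need the linearized version of this lemma.

\begin{lemma}\label{lem:linear}
Let $f$ be a real Radon measure on $\R$ with $|f|([-T,T])\leq CT^{7/4}$ for $T\geq1$. If $\int w'''(\rho,t-s)\,df(t)=0$ for all $\rho>0$ and $s\in\R$, then $f$ is a constant multiple of Lebesgue measure.
\end{lemma}

\begin{proof}
The Poisson kernels $P_\rho(t):=-2w'(\rho,t)$ form an approximate identity as $\rho\to0$. Moreover, $\partial_tP_\rho=-2w'''(\rho,\cdot)=O(t^{-2})$, uniformly in $\rho$. Let $\varphi\in C^\infty_c(\R)$. Integrating the hypothesis against $\varphi(s)$, we get $\int P_\rho*\partial_t\varphi\,df=0$. The integrand converges to $\partial_t\varphi$, and it is bounded by $C_\varphi(1+|t|)^{-2}$, which is $|f|$-integrable. Hence $\int\partial_t\varphi\,df=0$.
\end{proof}

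\section{The Key Lemma}\label{sec:key}

In this section, $(\Omega,\sigma)$ is any $A$-admissible pair.

\subsection{Flatness coefficients}
We start with an elementary comparison of half-spaces.

\begin{lemma}\label{lem:half}
Let $B=B(X_0,4r)$, and let $H=\{l>0\}$ and $H'=\{l'>0\}$ be vertical half-spaces with $|l(X_0)|\leq4r$ and $|l'(X_0)|\leq r$. Then
\[
|B\cap(H\triangle H')|\approx r^{n+1}\sup_B|l-l'|\approx\sup_\varphi\Bigl|\int\varphi\,(\chi_H-\chi_{H'})\,dX\Bigr|,
\]
where $\varphi$ runs over the $r^{-1}$-Lipschitz functions supported in $B$ with $|\varphi|\leq1$.
\end{lemma}

\begin{proof}
We may assume that $r=1$, $X_0=0$, and $l'=x_1-c$, with $|c|\leq1$. Put $g:=l-l'$ and $G:=\sup_B|g|\lesssim1$, and suppose that $G>0$. On $H\triangle H'$, we have $|l'|\leq|g|$, and $\chi_H-\chi_{H'}$ has the sign of $g$. The first fact gives $|B\cap(H\triangle H')|\lesssim G$. By the second, taking $\varphi$ to be $g/G$ times a fixed cutoff function, it remains to show that
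\[
\int_{B(0,3)\cap(H\triangle H')}|g|\,dX\gtrsim G^2.
\]
If $G$ is bounded away from zero, this follows by compactness. Suppose that $G$ is small. Since $|\nabla l|=1$, we have $|\partial_1g|=|\nabla g|^2/2\leq G^2$. Hence $|g|\gtrsim G$ on a fixed proportion of $\{x_1=c,\ |x'|<1,\ |t|<1\}$. From each such point, $H\triangle H'$ contains a segment parallel to $e_1$, of length $\approx G$, on which $|g|\gtrsim G$.
\end{proof}

For a cube $Q$, we define
\[
b(Q):=\min_H\frac{|B_Q\cap(\Omega\triangle H)|}{\ell(Q)^{n+2}}\lesssim1,
\]
where $H=\{l>0\}$ runs over the vertical half-spaces with $|l(Z_Q)|\leq\ell(Q)$. We fix a minimizer $H_Q=\{l_Q>0\}$. Suppose that $P$ is a child of $Q$, or that $\ell(P)=\ell(Q)$ and $\|Z_P-Z_Q\|\leq3\ell(Q)$. Then $B(Z_P,4\ell(P))\subset B_P\cap B_Q$, and Lemma \ref{lem:half} gives
\begin{equation}\label{eq:chain}
|l_P(X)-l_Q(X)|\lesssim(b(P)+b(Q))\,D_P(X),\qquad X\in\R^{n+1}.
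\end{equation}

For $j\leq0$, let $b^{(j)}(Q)$ be the value of $b$ on the cube of side length $2^{-j}\ell(Q)$ containing $Q$. For $j>0$, let
\[
b^{(j)}(Q):=\frac1{\sigma(Q)}\sum_{\substack{P\subset2B_Q\\ \ell(P)=2^{-j}\ell(Q)}}b(P)\sigma(P).
\]
Finally, we set $b^*(Q):=\sum_{j\in\mathbb Z}2^{-|j|/2}b^{(j)}(Q)$.

\begin{lemma}[Key Lemma]\label{lem:key}
For every $\eta>0$ there is $K=K(n,A,\eta)\geq1$ such that, for every cube $Q$,
\[
b(Q)\leq\eta\,b^*(Q)+K\bigl(\gamma_K(Q)+\osc(\nn,Q)\bigr).
\]
\end{lemma}

\subsection{Proof of the Key Lemma}
Suppose that the lemma fails for some $\eta$. Then there are $A$-admissible pairs $(\Omega_i,\sigma_i)$ and cubes $Q_i$, with $\ell(Q_i)=1$ and $Z_{Q_i}=0$, such that $\ve_i:=b(Q_i)$ is positive and
\begin{equation}\label{eq:contra}
b^*(Q_i)\leq\ve_i/\eta,\qquad\gamma_i(Q_i)+\osc(\nn_i,Q_i)\leq\ve_i/i.
\end{equation}
We write $a_i:=\langle\nn_i\rangle_{Q_i}$, and we denote by $M_i$ the matrix \eqref{eq:M} associated with $\sigma_i$.

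\smallskip
\emph{Step 1: the limit is a vertical half-space.}
Since $\ve_i\lesssim1$, Lemma \ref{lem:model} applies. We may assume that $a_i\to\kappa e_1$ and that the limit set is $\Omega=\{x_1>\psi(t)\}$. Every $Y\in\Omega^-$ belongs to $\mathcal W_i(Q_i)$ for large $i$, so $M_i(Y)\to0$. By weak convergence and the decay of $\nabla^2W$,
\[
0=\kappa\lim_{i\to\infty}(M_i)_{11}(Y)=\int_\R w''(\psi(t)-y_1,t-s)\,dt,\qquad Y=(y,s)\in\Omega^-.
\]
Lemma \ref{lem:rigid} gives $\psi=0$, so $\Omega=H:=\{x_1>0\}$. It follows that $\ve_i\to0$ and $l_{Q_i}\to x_1$. After spatial rigid motions tending to the identity, we may assume that $H_{Q_i}=H$ for all $i$ and that $Z_{Q_i}\to0$. We write $\sigma_H:=\partial_1\chi_H$, which is the measure $dx'\,dt$ on $\partial H$.

\smallskip
\emph{Step 2: the normalized height.}
Set $\lambda_i:=(\chi_{\Omega_i}-\chi_H)/\ve_i$. Let $Q^j$ be the ancestor of $Q_i$ of side length $2^j$. By \eqref{eq:contra}, $\sum_{k=0}^jb(Q^k)\leq2^{j/2}\ve_i/\eta$. By \eqref{eq:chain}, $|l_{Q^j}-x_1|$ is bounded on $B_{Q^j}$ by $C2^j$ times this sum. Comparing both $\Omega_i$ and $H$ with $H_{Q^j}$, we obtain
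\begin{equation}\label{eq:growth}
\int_{B(0,\rho)}|\lambda_i|\,dX\lesssim\eta^{-1}\rho^{n+5/2},\qquad\rho\geq1.
\end{equation}
Along a subsequence, $\lambda_i\,dX$ converges weakly to a real Radon measure $\lambda$ with the same growth. On each compact set disjoint from $\partial H$, we have $\lambda_i=0$ for large $i$. Hence $\lambda$ is supported on $\partial H$.

\smallskip
\emph{Step 3: the limit height is affine and independent of time.}
Let $2\leq k\leq n$. By \eqref{eq:contra}, for every test function $\varphi$,
\[
\int\varphi\,(a_{i,1}\nn_{i,k}-a_{i,k}\nn_{i,1})\,d\sigma_i=o(\ve_i).
\]
Since $\nn_{i,k}\sigma_i=\ve_i\partial_k\lambda_i$, this means that
\[
a_{i,1}\,\partial_k\lambda_i-\frac{a_{i,k}}{\ve_i}\,\partial_1\chi_{\Omega_i}\longrightarrow0
\]
in the sense of distributions. The first term converges to $\kappa\,\partial_k\lambda$, and $\partial_1\chi_{\Omega_i}\to\sigma_H\neq0$. Hence $a_{i,k}/\ve_i$ converges, and $\partial_k\lambda$ is a constant multiple of $\sigma_H$. Therefore, there are $v\in\R^{n-1}$ and a Radon measure $f$ on $\R$ such that, on $\partial H$,
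\[
d\lambda=(v\cdot x')\,dx'\,dt+dx'\,df(t).
\]
By \eqref{eq:growth}, $f$ satisfies the growth condition of Lemma \ref{lem:linear}.

Now fix $Y=(y,s)$ with $y_1<0$. By \eqref{eq:parts}, \eqref{eq:CM}, and \eqref{eq:contra},
\[
-\int_{\Omega_i}\partial_1^3W(X-Y)\,dX=a_{i,1}(M_i)_{11}(Y)+O_Y(\osc(\nn_i,Q_i))=o(\ve_i).
\]
On the other hand, $-\int_H\partial_1^3W(X-Y)\,dX=\int_\R\partial_tw(-y_1,t)\,dt=0$. Thus
\[
\int\partial_1^3W(X-Y)\lambda_i(X)\,dX\longrightarrow0.
\]
The kernel is $O(\|X-Y\|^{-n-3})$, so by \eqref{eq:growth} the tails of these integrals are uniformly small. Hence $\int\partial_1^3W(X-Y)\,d\lambda(X)=0$. We integrate first in $x'$. The term $v\cdot x'$ contributes $(v\cdot y')\int\partial_tw'(-y_1,t)\,dt=0$, and we are left with
\[
\int w'''(-y_1,t-s)\,df(t)=0.
\]
By Lemma \ref{lem:linear}, $\lambda=g(x')\,\sigma_H$ for an affine function $g$.

\smallskip
\emph{Step 4: the contradiction.}
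Consider the vertical half-spaces $H_i':=\{x_1+\ve_ig(x')>0\}$. Since $(\chi_{H_i'}-\chi_H)/\ve_i\to\lambda$ weakly, the functions
\[
\lambda_i':=(\chi_{\Omega_i}-\chi_{H_i'})/\ve_i
\]
are bounded in $L^1_{\mathrm{loc}}$ and tend to zero weakly as measures.

Fix $j\geq1$, and consider the cubes $P\subset2B_{Q_i}$ of side length $2^{-j}$. Their number is bounded independently of $i$. By Step 1, for large $i$ their centers lie within distance $2^{-j}$ of $\partial H_i'$, and the balls $B'_P:=B(Z_P,4\ell(P))$ cover $B_{Q_i}\cap(\Omega_i\triangle H_i')$. Lemma \ref{lem:half}, applied to $H_i'$ and $H_P$, gives
\[
\begin{aligned}
|B_P'\cap(\Omega_i\triangle H_i')|
&\lesssim|B'_P\cap(\Omega_i\triangle H_P)|+\sup_\varphi\Bigl|\int\varphi\,(\chi_{H_P}-\chi_{H_i'})\,dX\Bigr|\\
&\lesssim\ell(P)^{n+2}b(P)+\ve_i\sup_\varphi\Bigl|\int\varphi\,\lambda_i'\,dX\Bigr|.
\end{aligned}
\]
For fixed $j$, the functions $\varphi$ are uniformly bounded, equicontinuous, and supported in a fixed ball. So the last supremum tends to zero as $i\to\infty$, uniformly in $P$. For large $i$, the half-space $H_i'$ is a competitor in the definition of $b(Q_i)$. Summing over $P$ and using \eqref{eq:contra}, we get
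\[
\ve_i\leq C2^{-j}b^{(j)}(Q_i)+o(\ve_i)\leq C\eta^{-1}2^{-j/2}\ve_i+o(\ve_i),
\]
where $C$ is independent of $j$. For $j$ large enough, this is impossible. \qed

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $b(Q)^2$ is a Carleson sequence. For an integer $J\geq1$, let $\D^J(Q_0)$ be the family of cubes $Q\subset Q_0$ with $\ell(Q)\geq2^{-J}\ell(Q_0)$, and set
\[
\mathcal C_J:=\sup_{Q_0}\frac1{\sigma(Q_0)}\sum_{Q\in\D^J(Q_0)}b(Q)^2\sigma(Q).
\]
This quantity is finite, since $b\lesssim1$. We claim that
\begin{equation}\label{eq:shift}
\sum_{Q\in\D^J(Q_0)}b^{(j)}(Q)^2\sigma(Q)\lesssim(\mathcal C_J+|j|)\,\sigma(Q_0),\qquad j\in\mathbb Z.
\end{equation}
For $j\leq0$, we use $b\lesssim1$ for the first $|j|$ generations of cubes $Q$, and we group the other cubes according to their ancestors. For $j>0$, the Cauchy-Schwarz inequality and the bounded overlap of the balls $2B_Q$ in each generation bound the left-hand side by
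\[
C\sum_R\sum_{P\in\D^J(R)}b(P)^2\sigma(P)\lesssim\mathcal C_J\,\sigma(Q_0),
\]
where $R$ runs over the cubes of side length $2^{-j}\ell(Q_0)$ that meet $3B_{Q_0}$. This proves \eqref{eq:shift}.

We now square the inequality of Lemma \ref{lem:key} and sum over $\D^J(Q_0)$. We have $b^*(Q)^2\lesssim\sum_j2^{-|j|/2}b^{(j)}(Q)^2$, while $\gamma_K(Q)^2$ and $\osc(\nn,Q)^2$ are Carleson sequences, by Proposition \ref{prop:tb} and Lemma \ref{lem:osc}. Hence \eqref{eq:shift} gives
\[
\mathcal C_J\leq C\eta^2(\mathcal C_J+1)+C_\eta,
\]
where $C$ depends only on $n$ and $A$. We choose $\eta$ so that $C\eta^2\leq1/2$, absorb the term containing $\mathcal C_J$, and let $J\to\infty$. Thus $b(Q)^2$ is a Carleson sequence.

It remains to pass from $b$ to $\beta$, by telescoping as in \cite{Do85}. Let $Q$ be a cube and $Y\in\Sigma\cap B(Z_Q,2\ell(Q))$. For $j\geq0$, let $P_j(Y)$ be the cube of side length $2^{-j}\ell(Q)$ containing $Y$. Since $|l_{P_j(Y)}(Y)|\leq2^{1-j}\ell(Q)\to0$, the estimate \eqref{eq:chain} yields
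\[
\frac{|l_Q(Y)|}{\ell(Q)}\lesssim b(Q)+\sum_{j\geq0}2^{-j}b(P_j(Y)).
\]
If $Z\in Q$ and $\ell(Q)/2<r\leq\ell(Q)$, then $B(Z,r)\subset B(Z_Q,2\ell(Q))$. Using $l_Q$ in the definition of $\beta(Z,r)$ and applying the Cauchy-Schwarz inequality, we obtain
\[
\int_{\ell(Q)/2}^{\ell(Q)}\int_Q\beta(Z,r)^2\,d\sigma(Z)\,\frac{dr}r\lesssim\sum_{j\geq0}2^{-j}\sum_{\substack{P\subset B_Q\\ \ell(P)=2^{-j}\ell(Q)}}b(P)^2\sigma(P).
\]
We sum this inequality over $Q\subset Q_0$. For each $j$, a cube $P$ appears boundedly many times. All the cubes $P$ that appear lie in $2B_{Q_0}$ and have side length at most $\ell(Q_0)$. Since $b^2$ is a Carleson sequence, the sum is $\lesssim\sigma(Q_0)$. Every surface ball is covered by boundedly many cubes of comparable size, and \eqref{eq:UR} follows.
\end{proof}

\end{document}
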